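# A polynomial time approximation scheme for Euclidean buy-at-bulk network design

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the minimum cost communication network problem, posed by Gilbert in 1967 and now known as buy-at-bulk network design, $n$ pairs of points must be joined by paths that carry given demands. A link costs its length times a concave function of the demand it carries. We give a polynomial time approximation scheme for points in Euclidean space of any fixed dimension. To our knowledge the best previous ratio was $O(\log n)$, even in the plane.

## 1 Introduction

In 1967 Gilbert asked how to lay out a communication network when the number of channels between each two stations is prescribed, and a line with many channels is cheaper per channel than a line with few [17]. It then pays to send traffic out of its way in order to share a line. The same economy of scale governs pipelines, roads and freight. Under the name buy-at-bulk, the problem has become one of the central problems of network design.

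**The buy-at-bulk problem.** The input consists of $n$ pairs of terminals $s_i,t_i\in\mathbb R^d$, demands $a_i>0$, and an oracle for a nondecreasing concave function $f$ with $f(0)=0$. The function may jump at $0$. A solution is a finite graph with straight edges and arbitrary vertices, together with an $s_i$–$t_i$ path for each $i$. The *flow* $\varphi_e$ of an edge is the total demand of the paths that use it. We minimize $\sum_e f(\varphi_e)|e|$, where $|\cdot|$ denotes length, and write OPT for the infimum. Steiner forest is the case $f(x)=1$ for $x>0$, and multicommodity rent-or-buy is the case $f(x)=\min(x,M)$.

**Previous work.** In general metrics the algorithm of Awerbuch and Azar [5], with the tree embeddings of [15], has ratio $O(\log n)$. Andrews [2] ruled out a constant ratio unless NP has randomized quasi-polynomial time algorithms. Constant ratios are known for a single sink [18] and for rent-or-buy [20].

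Among geometric cases, Steiner tree has a polynomial time approximation scheme (PTAS) [3, 22], and so does Steiner forest [8, 11]. Czumaj et al. [13] and Adamaszek et al. [1] gave quasi-polynomial time schemes for variants in which polynomially bounded demand is sent from sources to a set of sinks. The latter also gave a PTAS for one sink and links of small capacity. For prescribed pairs and general $f$ we know of no improvement on $O(\log n)$.

**Our result.** We give a PTAS for arbitrary pairs, demands and concave costs.

**Theorem 1.1 (Main Theorem).** *For every fixed $d$ and $\epsilon>0$, Algorithm 1 runs in polynomial time and returns a buy-at-bulk solution in $\mathbb R^d$ of expected cost $(1+O(\epsilon))\mathrm{OPT}$. It can be made deterministic.*

The theorem also gives ratio $2+\epsilon$ when links are assembled from cables of capacity $u_\tau$ and price $c_\tau$. Indeed, the cheapest way to carry $x>0$ costs at most the concave function $\min_\tau c_\tau(1+x/u_\tau)$. It costs at least half of that, as one sees from the cable of least ratio $c_\tau/u_\tau$ among those used.

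**Where previous approaches fail.** Arora's method [3] needs a small interface between a box and its exterior, and there are two obstacles to one. First, a box may separate many pairs, and the two sides must agree on where each pair crosses. For Steiner forest it is enough to record connectivity, but here the length of every path matters. Second, Arora's patching pays for merging crossings with the crossings it removes. Where $f$ is nearly linear, merging saves almost nothing.

**Overview of our approach.** Our approach resembles the way Das and Mathieu [14] shrink the interface in vehicle routing, and borrows their thresholds and their red and black terminology. They store quantities only up to thresholds of ratio $1+\epsilon/\log n$. They keep exact information where few tour segments cross. Where many cross, they drop some of the demand, colour it red, and serve it by a crude algorithm. This is affordable because many crossings force the optimum to be expensive.

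We show that each pair can travel through a sequence of *hubs* at increasing and then decreasing scales. The pairs are thus replaced by *hops* between hubs, with a constant number of hops per location and scale.

A cut remembers the few hops that come from sparse regions. The hops from crowded regions become red and receive private straight links. The remaining paths can be moved to a coarse grid of portals plus one freely placed portal per face. The interface is the matrix of routing costs between portals, rounded to thresholds. It has $(\log\log n)^{O(1)}$ entries, so the running time is polynomial.

Section 2 gives the algorithm and Section 3 the dynamic program (DP). Section 4 proves the Structure Theorem, Section 5 bounds the cost of the red hops, and Section 6 removes the randomness.

**Related work.** We use several other known ideas.

- Describing $f$ by fixed and incremental costs is standard [18].
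- Cuts chosen by the DP come from Mitchell [22], and distances stored at portals from [4].
- Our hops resemble a well-separated pair decomposition [10].
- Dense regions are treated separately in [7], and badly cut objects in [12].
- The free portal is related to sparsity-sensitive patching [19].
- Lemma 4.1 is related to the shortcut theorems of [21, 6], and its potential argument is in the spirit of [9].

For vehicle routing itself, a PTAS was recently obtained by Friggstad et al. [16]. Our proofs do not invoke any of these results.

## 2 The Algorithm

We assume that $d\ge2$ and that $1/\epsilon\ge 2$ is an integer. The expression $O(\epsilon)$ hides an absolute constant. All other asymptotic notation may depend on $\epsilon$ and $d$. We use $n$ only as an upper bound on the number of pairs, so we may assume that it exceeds any given function of $\epsilon$ and $d$. Logarithms are binary. We often use that $f$ is subadditive and that $f(x)/x$ is nonincreasing.

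> **Algorithm 1: Buy-at-bulk approximation scheme**
>
> 1. Split the instance and compute cable types as in Section 2.1. Apply the next steps to each part.
> 2. Choose the scales at random and form the hops of Section 2.2.
> 3. Use the DP of Section 3 to find a structured solution of nearly minimum value.
> 4. Route each black hop along a path of least toll, and each red hop along its own straight segment.
> 5. Join each terminal to its first hub by a segment.
>
> Output: for each pair, the concatenation of its two segments and its hops, with loops removed.

### 2.1 Preprocessing

Let $\ell_i=|s_i-t_i|$, $\ell_{\max}=\max_i\ell_i$, $a_{\min}=\min_i a_i$ and $D=\sum_i a_i$. The next two lemmas are proved in Appendix A.

**Lemma 2.1.** *At an expected loss of a factor $1+O(\epsilon)$, we may assume the following for some $F=n^{O(1)}$.*

1. *The function $f$ is constant on $[D,\infty)$, and $1\le f(a_{\min})\le f(D)\le F$.*
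2. *Every $\ell_i$ is at least $\ell_*:=\epsilon\ell_{\max}/(nF)$.*
3. *The set of terminals has diameter $n^{O(1)}\ell_{\max}$.*

In particular $\ell_{\max}\le\mathrm{OPT}\le nF\ell_{\max}$.

**Lemma 2.2 (Cable types).** *We can compute $O(\log n)$ types $\tau=0,\dots,J$, with fixed costs $\sigma_\tau=\epsilon(1+\epsilon)^\tau$ and rates $\delta_0\ge\dots\ge\delta_J=0$, such that for all $x\ge a_{\min}$,*
$$f(x)/(1+\epsilon)\le\min_\tau(\sigma_\tau+\delta_\tau x)\le(1+\epsilon)f(x).$$

An edge $e$ of type $\tau$ has *fixed cost* $\sigma_\tau|e|$ and *toll* $\delta_\tau|e|$. The *typed cost* of a solution is the sum of the fixed costs plus, for each path, its demand times its total toll. By Lemma 2.2 we can pass between cost and typed cost, in either direction, at a factor $1+\epsilon$.

### 2.2 Hubs and hops

Section 4.1 fixes integer constants $A$, $G$ and $\Lambda$. Here $A$ and $\Lambda$ are powers of two, $A\ge3\sqrt d$, and $2^G\ge3A$. Choose the unit of length so that $\lambda_*:=\ell_*/(3A2^G)$ is a sufficiently large power of two of size $n^{\Theta(1)}$.

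We use three slowly growing parameters:

- $L=\Theta(\log n)$, large enough to exceed the levels and depths of the dissections defined below;
- $P$, a power of two in $[L^3,2L^3)$;
- $r$, a power of two in $[\log^3P,\,2\log^3P)$.

Pick $g$ uniformly from $\{0,\dots,G-1\}$. The *scales* are $\lambda_k=2^{g+kG}\lambda_*$ for $k\ge0$. A *cell* of scale $\lambda_k$ is a half-open cube of the grid $\lambda_k\mathbb Z^d$. Let $Q_k(v)$ be the cell of that scale containing $v$.

For pair $i$, let $k$ be the largest index with $3A\lambda_k\le\ell_i$. Its *itinerary* is
$$Q_0(s_i),\dots,Q_k(s_i),\ Q_k(t_i),\dots,Q_0(t_i).$$

**Definition 2.1 (Hops and hubs).** A *hop* $B$ is an unordered pair of cells that are consecutive in some itinerary.

- Its *demand* $x_B$ is the total demand of the pairs that use it. Its *weight* is $w_B=f(x_B)$.
- Its *scale* $\lambda_B$ and *centre* are those of its smaller cell, with a tie broken arbitrarily.
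- Its *zone* $Z_B$ is the cube of side $\Lambda\lambda_B$ about its centre.

A *hub* for a cell of scale $\lambda$ is a point of $(\lambda/P)\mathbb Z^d$ within $\ell_\infty$-distance $2\lambda$ of the centre of the cell.

A solution will choose one hub for each cell that occurs in an itinerary. We take $\Lambda$ large enough that $Z_B$ contains every possible hub of both cells of $B$. Each cell belongs to $O(1)$ hops, so each point lies in $O(1)$ zones of each scale.

### 2.3 The Structure Theorem

A *box* is an axis-parallel box with corners in $(\mathbb Z+\frac12)^d$. Its *level* is the least $j$ such that its diameter is at most $2^j$. Fix a cubical box of side $n^{O(1)}$ that contains all zones.

A *dissection* is a binary tree of boxes with this cube as root. A box of level at most $\log r$ is a leaf. Every other box is *cut* into two children by a hyperplane perpendicular to a longest side, at a half-integer coordinate in the middle third of that side.

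The sides of a box then differ by a factor of at most $3$, and the level drops by at most $2$ from parent to child. A ball of radius $O(2^j)$ meets $O(1)$ boxes of level $j$.

The *home* of a hop is the smallest box containing its zone. Zones are larger than leaves, so the cut of the home passes through the zone.

**Definition 2.2 (Structured solution).** A structured solution consists of a dissection, a hub for each cell, a colouring of the hops black and red, and a graph with typed edges. A black hop $B$ is *active* at a box $C$ of level $j$ if its home is a proper ancestor of $C$, its zone meets $C$, and $\lambda_B\le P2^j$. For every box $C$, of level $j$, we require the following.

1. At most $r^2$ hops are active at $C$. At most $r^2$ black hops have home $C$, and each of these has scale at least $2^j/P$.
2. The *portals* of $C$ are the points of $\max(1,2^j/r)\mathbb Z^d$ in $C$, the hubs of its active hops that lie in $C$, and at most $2d$ further integer points of $C$, called *free portals*.
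3. The vertices of the graph are the portals. Portals of different boxes are different vertices, even at the same point. Each edge belongs to a box, and an edge belonging to $C$ joins two portals of $C$ or its children.

Let $N_C$ consist of the edges belonging to $C$ and its descendants. The two hubs of a black hop $B$ with home $C$ are portals of children of $C$. Let $\mathrm{toll}(B)$ be the least toll of a path between them in $N_C$. The *value* of the structured solution is
$$\sum_e\sigma_{\tau(e)}|e|+\sum_{B\text{ black}}x_B\,\mathrm{toll}(B)+\sum_{B\text{ red}}w_B\operatorname{diam}(Z_B).$$

**Theorem 2.3 (Structure Theorem).** *In expectation over $g$, the least value of a structured solution is at most $(1+O(\epsilon))\mathrm{OPT}$.*

### 2.4 Choosing the red hops

The solution constructed for Theorem 2.3 drops only hops of the following kind.

**Definition 2.3.** Let $q\ge0$ be an integer. A hop $B$ is *$q$-crowded* if at least $r2^q$ hops of scale $\lambda_B$ and weight at least $w_B$ have their centres within distance $2^q\lambda_B$ of its centre. It is *$q$-expendable* if it is $q$-crowded or if $2^q>P$.

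A random cut in a box of size $2^q\lambda_B$ meets $Z_B$ with probability $O(2^{-q})$. The next theorem therefore says that we can afford to drop the expendable hops that are cut.

**Theorem 2.4.** *For every $g$,*
$$\sum_{q\ge0}2^{-q}\sum_{B\ q\text{-expendable}}w_B\lambda_B=o(1)\cdot\mathrm{OPT}.$$

### 2.5 Proof of Theorem 1.1

**Lemma 2.5 (Dynamic Program).** *A structured solution whose value is within a factor $1+2\epsilon$ of the least value can be found in polynomial time.*

By Lemma 2.2 and subadditivity, the paths of Step 4 cost at most $1+\epsilon$ times the value of the structured solution. Each segment of Step 5 has length at most $A\lambda_0\le\ell_*/3$. These segments therefore cost at most $2nF\ell_*/3\le\epsilon\,\mathrm{OPT}$. Removing loops only lowers flows. Theorem 1.1 now follows from Lemma 2.1, Theorem 2.3 and Lemma 2.5, with the derandomization in Section 6. ∎

## 3 The Dynamic Program

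This section proves Lemma 2.5.

**The DP table.** The *thresholds* are $0$, $\infty$ and the integer powers of $1+\epsilon/L$. A *configuration* of a box $C$ specifies:

- its active hops and their hubs;
- its free portals;
- a matrix $M_C$ with a threshold for each two portals.

The matrix is defined from the leaves upward. Take the edges belonging to $C$, with their tolls. For each child $C'$, join every two of its portals $u,v$ by an edge of toll $M_{C'}(u,v)$. In this *local graph*, compute the least tolls between portals of $C$ and round them up to thresholds. The depth is less than $L$, so $M_C$ lies between the true tolls in $N_C$ and $(1+\epsilon/L)^L\le1+2\epsilon$ times these.

The table has an entry for each box and configuration. It stores the least possible sum of the fixed costs in $N_C$ and the charges for all hops with zone inside $C$. A red hop is charged $w_B\operatorname{diam}(Z_B)$. A black hop is charged $x_B$ times its toll in the local graph of its home.

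**Computing the table entries.** At a leaf we try all typed graphs on the portals. At any other box $C$ we try all choices of:

- the cut;
- the black hops with home $C$, and their hubs;
- the configurations of the two children;
- the typed edges belonging to $C$, at most one for each two vertices.

A choice is *consistent* if it respects Definition 2.2 and the following three conditions.

1. Among the hops that are active at $C$ or black with home $C$, any two that share a cell give it the same hub.
2. A child of level $i$ lists exactly those of these hops that have scale at most $P2^i$ and whose zones meet it. It lists them with the same hubs.
3. The local graph yields $M_C$.

We minimize over consistent choices. The objective is the sum of the children's entries, the fixed costs belonging to $C$, and the charges for hops with home $C$. The answer is the least entry of the root with no active hops.

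We must check that hubs are chosen consistently throughout the tree. Suppose that black hops $B$ and $B'$ share a cell. Their zones intersect, so their homes are nested. Say that the home of $B$ is a proper ancestor of the home of $B'$. We have $\lambda_B\le2^G\lambda_{B'}\le P\lambda_{B'}$, so $B$ is active at the home of $B'$. Condition 1 applies there, as it does when the homes coincide. A cell that lies in no black hop receives an arbitrary hub.

**Analysis of the dynamic program.** There are $n^{O(1)}$ boxes, and $n^{O(1)}$ choices of free portals for each. A hop that is active at a box of level $j$, or black with that home, has scale in $[2^j/P,\,P2^j]$. This leaves $P^{O(1)}$ candidate hops, each with $P^{O(1)}$ choices of hubs. Hence there are $P^{O(r^2)}$ choices of hops and hubs.

A box has $O(r^d)$ portals. Consider a simple path of positive toll, and let $\delta_\tau$ be the largest rate on its edges of positive length. Its vertices are integer points, so its toll lies in $[\delta_\tau,\,n^{O(1)}\delta_\tau]$. Thus only $L^{O(1)}$ thresholds can occur. There are $L^{O(r^{2d})}$ matrices and typed edge sets.

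Since $r=O((\log\log n)^3)$, both $P^{O(r^2)}$ and $L^{O(r^{2d})}$ are $n^{o(1)}$. The running time is polynomial. ∎

## 4 Proof of the Structure Theorem

### 4.1 Routing through hubs

We begin with a geometric lemma, proved in Appendix B. Networks are abstract graphs drawn with straight edges, which may be subdivided at any point. Diameters are Euclidean.

**Lemma 4.1 (Shortcuts).** *For every $\eta>0$ there are $A_0$ and $\kappa_0$, depending only on $\eta$ and $d$, with the following property. Let $T$ be a finite forest, and let $\lambda_0,\lambda_1,\dots$ be positive numbers with $\lambda_{k+1}\ge2A_0\lambda_k$. One can add at most $\eta|T|/\lambda_0$ segments, of total length at most $\eta|T|$, so that the following holds for all $k$. If $x,y\in T$ lie in components of $T$ of diameter at least $A_0\lambda_k$, and $|x-y|\le(\sqrt d+4)\lambda_k$, then they are joined by a path of length at most $\kappa_0\lambda_k$.*

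Put $\eta=\epsilon^2$, and let $A\ge\max(A_0+1,3\sqrt d)$ be a power of two. By Lemma A.1 there is a typed network $N^0$ with $O(n^2)$ edges, with simple paths $\pi_i$, whose typed cost is $(1+O(\epsilon))\mathrm{OPT}$.

Traverse $\pi_i$ from one of its ends $v$, and let $\lambda$ be a power of two. If the path reaches distance $A\lambda$ from $v$, then $v$ has an *arm* of scale $\lambda$. This is the subpath from the first point at distance $\lambda$ from $v$, called the *start*, to the first point at distance $A\lambda$.

Apart from finitely many points, each point of $\pi_i$ lies in at most $\log A$ arms of each end. Call an arm *selected* if its scale is one of the $\lambda_k$. Then
$$\mathbb E_g\sum_{\alpha\text{ a selected arm of }\pi_i}\mathrm{toll}(\alpha)\le\frac{2\log A}{G}\,\mathrm{toll}(\pi_i).\tag{1}$$

**Lemma 4.2 (Links).** *There is a constant $\kappa$, independent of $G$, for which the following holds. We can add $n^{O(1)}$ typed edges to $N^0$, of total fixed cost $O(\epsilon)\mathrm{OPT}$, with this property. Let $\alpha,\alpha'$ be selected arms of the same scale $\lambda$ whose starts are within distance $(\sqrt d+2)\lambda$. Then their starts are joined by a walk, called a link, of length at most $\kappa\lambda$ and toll at most $\kappa\max(\mathrm{toll}(\alpha),\mathrm{toll}(\alpha'))$.*

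*Proof.* The *class* of an arm $\alpha$ of scale $\lambda$ is the least $\tau$ with $\eta\delta_\tau\lambda\le\mathrm{toll}(\alpha)$. It exists because $\delta_J=0$. Let $N_{\ge\tau}$ consist of the edges of $N^0$ of type at least $\tau$. If $\alpha$ has class at least $\tau$, then all edges outside $N_{\ge\tau}$ have rate greater than $\mathrm{toll}(\alpha)/(\eta\lambda)$. Hence
$$|\alpha\setminus N_{\ge\tau}|\le\eta\lambda.\tag{2}$$

Fix $\tau$. We build a forest $T\subseteq N^0$, initially empty. Process the selected arms of class at least $\tau$ in order of decreasing scale. For an arm of scale $\lambda$, take its initial part up to its first point in $T$, or the whole arm if it avoids $T$. Add this part to $T$ if it is longer than $\lambda$.

At every step, each component of $T$ contains a whole arm of at least the current scale. So each processed arm, within length $\lambda$ of its start, reaches a component of diameter at least $(A-1)\lambda\ge A_0\lambda$.

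By (2), $|T\setminus N_{\ge\tau}|\le\eta|T|$, and so $|T|\le2|N_{\ge\tau}|$. Add a parallel copy of $T\setminus N_{\ge\tau}$, and add the segments that Lemma 4.1 provides for $T$. Give all of them type $\tau$. Summed over $\tau$, their fixed cost is at most
$$4\eta\sum_\tau\sigma_\tau|N_{\ge\tau}|\le\frac{8\eta}{\epsilon}\sum_{e\in N^0}\sigma_{\tau(e)}|e|=O(\epsilon)\mathrm{OPT}.$$
There are $O(n\log n)$ selected arms, and $|N^0|/\lambda_0=n^{O(1)}$. So the number of edges is $n^{O(1)}$, and this bound does not depend on the unit of length.

Now let $\tau$ be the class of whichever of $\alpha,\alpha'$ has the larger toll $c$. Both arms have class at least $\tau$. Follow each of them, for length at most $\lambda$, to a large component of the forest built for $\tau$. Join the two points reached using Lemma 4.1. The resulting walk has length at most $(2+\kappa_0)\lambda$ and toll at most $2c+\delta_\tau\kappa_0\lambda\le(2+\kappa_0/\eta)c$. Take $\kappa=2+\kappa_0/\eta$. ∎

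Choose $G$ with $2^G\ge3A$ and $G\ge(\kappa\log A)/\epsilon$.

**Lemma 4.3 (Hop network).** *If $\Lambda$ is large enough, there are hubs, a network $N$ with integer vertices, and for each hop $B$ a simple path $\pi_B\subseteq Z_B$ in $N$ between its hubs, with the following property. When each $\pi_B$ carries $x_B$, the cost of $N$ is at most $(1+O(\epsilon))\mathrm{OPT}$ in expectation over $g$.*

*Proof.* Let $Q$ be a cell of scale $\lambda$. Each terminal in $Q$ whose itinerary contains $Q$ has an arm of scale $\lambda$. The starts of these arms are within $(\sqrt d+2)\lambda$ of each other. Let the provisional hub of $Q$ be the start of an arm of least toll among them.

For each of these arms $\alpha$, insert into its path an excursion along a link, from the start of $\alpha$ to the hub and back. This adds toll at most $2\kappa\,\mathrm{toll}(\alpha)$. Since $3A\lambda_k\le\ell_i$, the arms used at $s_i$ precede those used at $t_i$. So each pair now visits the hubs of its itinerary in order.

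The portion between hubs of scales $\lambda_k$ and $\lambda_{k+1}$ stays within distance $(\kappa+1)\lambda_{k+1}$ of the terminal. It remains to confine the middle portion, between the two hubs of largest scale $\lambda$.

Let $\lambda'$ be the least scale that is at least $\ell_i$, so that $\lambda<\lambda'\le2^{2G}\lambda$. If $\pi_i$ stays within distance $(A+1)\lambda'$ of $s_i$, we do nothing. Otherwise both $s_i$ and $t_i$ have an arm of scale $\lambda'$, and the two starts are within distance $3\lambda'$. We replace the part of $\pi_i$ between these starts by a link. In both cases the middle portion stays within distance $O(\lambda)$ of $s_i$.

By (1), all these changes increase the expected toll of pair $i$ by $O(\epsilon)\,\mathrm{toll}(\pi_i)$. For each hop, route all its demand along the portion of least toll among the pairs that use it. This does not increase the typed cost. From now on we forget the types and measure cost by $f$.

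Next, join each provisional hub of scale $\lambda$ to the nearest point of $(\lambda/P)\mathbb Z^d$, which becomes the hub. This costs $O(1/P)\sum_Bw_B\lambda_B$, which is $O(L/P)\mathrm{OPT}$ by Corollary 5.2.

Finally, round all vertices to integer points and remove loops from the paths. Each of the $n^{O(1)}$ edges grows by at most $\sqrt d$ and costs at most $F$ per unit length. The increase is at most $\epsilon\,\mathrm{OPT}$ if $\lambda_*$ is a large enough polynomial. Each $\pi_B$ lies within distance $O(\lambda_B)$ of the centre of $B$, and this determines $\Lambda$. ∎

For the rest of the section fix $g$, the network $N$, the paths $\pi_B$ and their flows $\varphi_e$. Each edge is used by $O(L)$ hops, and each of them has $w_B\le f(\varphi_e)$. Therefore
$$\sum_Bw_B|\pi_B|=O(L)\,\mathrm{cost}(N).\tag{3}$$

### 4.2 One free portal per face

Let $H$ be an axis-parallel hyperplane at a half-integer coordinate. An edge $e$ that crosses $H$ does so at a point $p_e$, to which we give weight $f(\varphi_e)$. Coincident crossings count separately. Each edge $e$ crosses at most $\sqrt d\,|e|$ such hyperplanes.

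For $e\in\pi_B$, call $(B,e)$ *regular at level $i$* if $\lambda_B\ge2^i/P$ and at most $P$ crossings of $\pi_B$ with $H$ lie within distance $2^i$ of $p_e$. Let $X_i$ be the set of crossings $e$ for which some $(B,e)$ is regular at level $i$. Then $X_0\supseteq X_1\supseteq\dots\supseteq X_L$.

A ball of radius $2^{i+1}$ meets the zones of $O(P^d+L)$ hops of scale at least $2^i/P$. It is covered by $O(1)$ sets of diameter $2^i$, so each of these hops has $O(P)$ regular crossings in it. Hence the ball contains $P^{O(1)}$ members of $X_i$.

For $e\in X_i$, let $W_i(e,\rho)$ be the weight of $X_i$ in the closed ball of radius $\rho$ about $p_e$. The *core radius* $\rho_i(e)$ is the least $\rho\ge0$ with
$$W_i(e,\rho)>\tfrac12W_i(e,2^{i+1}).$$

**Claim 4.4.** *Let $S\subseteq X_i$ have diameter at most $2^i$, and let $m\in S$ have the least core radius. Then $|p_e-p_m|\le2\rho_i(e)$ for all $e\in S$.*

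*Proof.* We may assume that $\rho_i(e)\le2^i$. The core balls of $e$ and $m$ then both lie in the intersection of the balls of radius $2^{i+1}$ about $p_e$ and $p_m$. Each holds more than half the weight of that intersection, so they meet. ∎

At most levels the core radii are very small. Appendix C proves this in the following form.

**Lemma 4.5.** *For every $H$,*
$$\sum_{i=0}^{L}\sum_{e\in X_i}f(\varphi_e)\min\Big(\frac1r,\frac{\rho_i(e)}{2^i}\Big)=O\Big(\frac{\log r\,\log P}{r}\Big)\sum_{e\text{ crossing }H}f(\varphi_e).$$

### 4.3 Choosing the cuts

Let $C$ be a box of level $j>\log r$, and let $H$ be one of its $\Omega(2^j)$ possible cuts. Let $m_B(C,H)$ be the number of crossings of $\pi_B$ with $H$ within distance $2^j$ of $C$. Define
$$\Gamma(C,H)=\sum_{i=\log r-1}^{j}\ \sum_{e\in X_i,\ p_e\in C}f(\varphi_e)\Big(1+\min\big(2^i/r,\rho_i(e)\big)\Big)+\frac{2^j}{P}\sum_Bw_B\,m_B(C,H).$$

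If we cut along $H$, the hops with home $C$ are those whose zones lie in $C$ and meet $H$. For such a hop write $2^j=2^q\lambda_B$. Colour it red if it is $q$-expendable, and black otherwise. Black hops then have scale at least $2^j/P$.

Let $H$ be uniformly random. For each $q\le\log P$, fewer than $r2^q$ hops of scale $2^{j-q}$ have their zone in $C$ and are not $q$-crowded. Otherwise the lightest of them would be $q$-crowded. Each is cut with probability $O(2^{-q})$. The expected number of black hops is thus $O(r\log P)$.

By Markov's inequality there is an $H$ for which three quantities are all at most four times their expectations: $\Gamma(C,H)$, the charge for the red hops, and the number of black hops. We build the dissection from the root down, choosing such a cut $H_C$ in each box $C$.

**Claim 4.6.** *Condition 1 of Definition 2.2 holds.*

*Proof.* Since $O(r\log P)\le r^2$, only the active hops remain to be counted. Let $B$ be active at a box $C$ of level $j$, and let $H$ be the cut of its home.

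At most $2d$ ancestors of $C$ have a cut that contains a face of $C$. They contribute $O(r\log P)$ hops.

Suppose that $H$ contains no face of $C$. Then a later parallel cut separates $C$ from $H$. That cut lies in the middle third of a box containing $C$, so $H$ is at distance $\Omega(2^j)$ from $C$. The zone $Z_B$ meets both $H$ and $C$. Hence $\Omega(2^j)\le\lambda_B\le P2^j$, and there are $O(\log P)$ such hops. ∎

**Claim 4.7.** *The red hops are charged $o(1)\cdot\mathrm{OPT}$ in total, and $\sum_C\Gamma(C,H_C)=o(1)\cdot\mathrm{cost}(N)$.*

*Proof.* A zone lies in $O(1)$ boxes of each level, and $\operatorname{diam}(Z_B)=O(\lambda_B)$. The red charges are therefore at most a constant times the sum in Theorem 2.4.

For a box of level $j$ we have $\Gamma(C,H_C)=O(2^{-j})\sum_H\Gamma(C,H)$. Each crossing is within distance $2^j$ of $O(1)$ boxes of level $j$. Sum over all boxes, using $\sum_{j\ge i}2^{-j}\le2^{1-i}$. By Lemma 4.5, the first terms of $\Gamma$ contribute
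$$O\Big(\frac1r+\frac{\log r\,\log P}{r}\Big)\mathrm{cost}(N).$$
The second terms contribute $O(L/P)\sum_Bw_B|\pi_B|$, which is $O(L^2/P)\,\mathrm{cost}(N)$ by (3). Both factors tend to zero. ∎

### 4.4 Moving the paths to portals

If an edge of $N$ passes through the intersection of two cuts, we break the tie by an infinitesimal translation of $N$.

Let $C'$ be a box of level $i$, and consider a face of it that lies in a cut $H$. Among the members of $X_i$ on this face, if there are any, take one of least core radius. Make the nearest integer point of $C'$ a free portal. For each $e\in X_i$ on the face, let $u(C',e)$ be the portal of $C'$ nearest to $p_e$. By Claim 4.4 and the spacing of the grid portals,
$$|u(C',e)-p_e|=O\big(1+\min(2^i/r,\rho_i(e))\big).\tag{4}$$
Also fix an arbitrary portal $o(C')$ of $C'$.

We now reroute each black hop $B$. Its path lies in its home, so it crosses only the cuts of its home and of descendants of its home.

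Suppose that an edge $e\in\pi_B$ crosses the cut of $C$. On each side of the cut, the proper descendants of $C$ that contain $p_e$ form a chain ending in a leaf. The new walk ascends the chain on the first side and descends the chain on the second. In each box $C'$ of these chains it visits $u(C',e)$ if $(B,e)$ is regular at the level of $C'$, and $o(C')$ otherwise. Inside a leaf the walk keeps its original vertices, which are all portals.

Each hub of $B$ is a portal of every proper descendant of the home that contains it. Indeed, at such a box of level $i$, either $B$ is active, or $\lambda_B/P>2^i$ and the hub is a grid portal. We join these copies of the hub by edges of length zero. We now have a walk of the kind that Definition 2.2 requires, and we remove its loops.

Call an edge of the new path *standard* if neither end was chosen by the rule $o(C')$. The standard edges that arise from a given $e$ all lie in one set that does not depend on $B$. By the triangle inequality, the total length of this set is at most
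$$|e|+2\sum|u(C',e)-p_e|.$$
The sum is over the cuts that $e$ crosses and the boxes of their chains for which $u(C',e)$ is defined. Each edge of the set inherits flow at most $\varphi_e$ from $e$. A chain has $O(1)$ boxes per level. So by (4) and subadditivity, the standard edges cost at most $\mathrm{cost}(N)$ plus a constant times the first terms of $\sum_C\Gamma(C,H_C)$.

It remains to pay for the other edges. Suppose that $B$ was sent to $o(C')$, where $C'$ has level $i$. The new path is simple, so it has at most two edges at that vertex. They cost $O(w_B2^i)$.

Let the crossing responsible lie on the cut of $C$, which has level $j$. We have $\lambda_B\ge2^j/P\ge2^i/P$, yet the crossing is not regular at level $i$. Thus more than $P$ crossings of $\pi_B$ with $H_C$ lie within distance $2^i$ of $C'$. Spread the cost evenly over them. For fixed $C$, each crossing is charged by $O(1)$ boxes of each level $i\le j$, and so receives $O(w_B2^j/P)$ in all. These edges therefore cost at most a constant times the second terms of $\sum_C\Gamma(C,H_C)$.

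By Claim 4.7, the black paths cost at most $(1+o(1))\,\mathrm{cost}(N)$. Give each edge its best type. We obtain a structured solution of value at most
$$(1+\epsilon)(1+o(1))\,\mathrm{cost}(N)+o(1)\cdot\mathrm{OPT}.$$
Lemma 4.3 completes the proof of Theorem 2.3. ∎

## 5 Proof of Theorem 2.4

This section does not use Section 4.

### 5.1 A lower bound from shells

The *shell* of a hop $B$ is the set of points whose $\ell_\infty$-distance from its centre lies in $[\lambda_B,2\lambda_B]$. A set *supports* $B$ if the distances attained by its points in the shell form a set of measure at least $\lambda_B/2$.

**Lemma 5.1.** *There is a finite set $S$ of segments $e$ with weights $w_e$, such that $\sum_ew_e|e|=O(\mathrm{OPT})$ and each hop $B$ is supported by the segments of weight at least $w_B$.*

*Proof.* Start with the edges of a solution of cost at most $2\,\mathrm{OPT}$, with weights $f(\varphi_e)$. For each hop $B$ that is not supported by the edges with $\varphi_e\ge x_B$, add a segment of length $\lambda_B$ and weight $w_B$ across its shell.

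To pay for these segments, let pair $i$ own the share $a_if(\varphi_e)/\varphi_e$ of the cost per unit length of each edge on its path. Consider a hop $B$ that received a segment. The path of each pair $i$ that uses $B$ crosses the whole shell. Inside the shell it therefore has length at least $\lambda_B/2$ on edges with $\varphi_e<x_B$. On these edges $f(\varphi_e)/\varphi_e\ge w_B/x_B$. So the pairs that use $B$ own at least $w_B\lambda_B/2$ in its shell.

The shell lies at $\ell_\infty$-distance between $\lambda_B/2$ and $5\lambda_B/2$ from a terminal of each such pair. A pair uses at most two hops of each scale. Hence each share is counted $O(1)$ times. ∎

The shell of $B$ contains weighted length at least $w_B\lambda_B/2$ of $S$, and each point lies in $O(L)$ shells. This gives the following bound.

**Corollary 5.2.** $\sum_Bw_B\lambda_B=O(L)\,\mathrm{OPT}$.

### 5.2 Crowded hops

For crowded hops the factor $L$ disappears.

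**Lemma 5.3.** *For each $q$, we have $\sum_{B\ q\text{-crowded}}w_B\lambda_B=O(q+1)\,\mathrm{OPT}$.*

*Proof.* Fix a power of two $\theta$. Call a hop *heavy* if its weight is at least $\theta$. Let $S_\theta$ consist of the segments of $S$ of weight at least $\theta$. We show that the scales of the heavy $q$-crowded hops sum to $O(q+1)|S_\theta|$. Multiplying by $\theta$ and summing over $\theta$ then proves the lemma, because $\sum_\theta\theta|S_\theta|=O(\mathrm{OPT})$.

Let $b=3+2\sqrt d$. Split the scales into $O(q+1)$ families, such that within a family any two scales differ by a factor of at least $2b2^q$. We work within one family.

For each scale $\lambda$, choose a maximal set $Y_\lambda$ of centres of heavy $q$-crowded hops of that scale, with pairwise distances greater than $2^{q+1}\lambda$. Let $\mathcal B_\lambda$ be the set of heavy hops of scale $\lambda$ whose centres are within $2^{q+1}\lambda$ of $Y_\lambda$. It contains all the heavy crowded hops of that scale, and $\#\mathcal B_\lambda\ge r2^q\,\#Y_\lambda$. It is enough to bound
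$$\Sigma=\sum_\lambda\lambda\,\#\mathcal B_\lambda.$$

A *blob* of scale $\lambda$ is a ball of radius $b2^q\lambda$ about a point of $Y_\lambda$. The blobs have three properties.

- Their diameters sum to at most $2b\Sigma/r$.
- A blob of scale less than $\lambda$ has diameter at most $\lambda$.
- For $B\in\mathcal B_\lambda$, one blob of scale $\lambda$ contains all points within distance $\lambda$ of the shell of $B$.

Regard points as having scale $0$. A point or blob of scale less than $\lambda$ is *exposed to $\lambda$* if it is not contained in any blob whose scale is strictly between its own and $\lambda$.

Let $B\in\mathcal B_\lambda$. Each point of its shell is either exposed to $\lambda$ or lies in a blob exposed to $\lambda$. To see this, take a largest blob of scale less than $\lambda$ that contains the point, if there is one. Since $S_\theta$ supports $B$,
$$\lambda/2\le\big|\{\text{exposed points of }S_\theta\text{ in the shell}\}\big|+\sum_{\text{exposed blobs }K\text{ meeting the shell}}\operatorname{diam}K.$$

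Any point or blob counted here is contained in a blob of scale $\lambda$, so it is not exposed to any larger scale. It is therefore counted at only one scale, and there by $O(1)$ hops. Summing over all $B$ gives $\Sigma/2\le O(|S_\theta|)+O(\Sigma/r)$. As $r$ is large, $\Sigma=O(|S_\theta|)$. ∎

We can now prove Theorem 2.4. By Corollary 5.2, the terms with $2^q>P$ sum to $O(L/P)\,\mathrm{OPT}$.

A ball of radius $2^q\lambda$ contains the centres of $O(2^{qd})$ hops of scale $\lambda$. So $q$-crowded hops exist only for $q\ge q_0$, where $q_0=(\log r)/d-O(1)$. By Lemma 5.3 the remaining terms sum to at most
$$\sum_{q\ge q_0}O\big((q+1)2^{-q}\big)\,\mathrm{OPT}.$$
Both bounds are $o(1)\cdot\mathrm{OPT}$. ∎

## 6 Derandomization

The algorithm makes two random choices. The first is an offset in the proof of Lemma 2.1, which has $1/\epsilon$ values. The second is $g$, which has $G$ values for each part of the instance. We try every offset, keep the best $g$ for each part, and return the cheapest result. The random cuts of Section 4.3 occur only in the analysis, since the DP tries all cuts.

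## Appendix A: Technical Tools

*Proof of Lemma 2.1.* Discard pairs with $s_i=t_i$. We may assume that $f(x)>0$ for $x>0$, since otherwise $f=0$.

Let $\beta=n/\epsilon$, and give pair $i$ the rank $\lfloor\log_\beta f(a_i)\rfloor$. Partition the ranks into intervals of $1/\epsilon$ consecutive integers, with a uniformly random offset. Treat the pairs of each interval as a separate instance.

To bound the loss, take any solution and give each instance its own copy of the edges it uses. Let $t$ be the highest rank on an edge $e$.

- The instance containing rank $t$ pays at most $f(\varphi_e)|e|$.
- With probability $\epsilon$, rank $t-1$ belongs to another instance, which also pays at most $f(\varphi_e)|e|$.
- By subadditivity, all other instances together pay at most $n\beta^{t-1}|e|\le\epsilon f(\varphi_e)|e|$.

The expected loss is thus a factor of at most $1+2\epsilon$. Put $F=n\beta^{1/\epsilon}$. In each instance, and in each subinstance formed below, scale $f$ so that $f(a_{\min})=1$. Then $f(D)\le F$. Simple paths never produce a flow above $D$, so we may make $f$ constant beyond $D$.

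Let $U=nF\ell_{\max}\ge\mathrm{OPT}$. A solution of cost at most $2U$ uses edges of total length at most $2U$. Link any two terminals at distance at most $2U$. The components of this relation can then be solved independently. Repeat the splitting, with each component's own $\ell_{\max}$, until no instance splits. The terminals of each instance then have diameter at most $4nU$.

Finally, serve each pair with $\ell_i<\ell_*$ by its own segment and remove it. This costs at most $nF\ell_*\le\epsilon\,\mathrm{OPT}$. Truncate $f$ again at the new total demand. ∎

*Proof of Lemma 2.2.* Let $J$ be least with $\sigma_J\ge f(D)$. Let $Y$ consist of the numbers $a_{\min}(1+\epsilon)^k$ for $k\ge0$, up to the first one that is at least $D$. Its size is polynomial in the input length. Define
$$\delta_\tau=\max_{y\in Y}\frac{\max(0,\,f(y)-\sigma_\tau)}{y}.$$
Given $x\ge a_{\min}$, let $y$ be the least member of $Y$ with $y\ge\min(x,D)$. Then for every $\tau$,
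$$f(x)\le f(y)\le\sigma_\tau+\delta_\tau y\le(1+\epsilon)(\sigma_\tau+\delta_\tau x).$$

For the other inequality, let $\sigma+\delta y$ be a supporting line of $f$ at $x$. We have $\delta\ge0$ and $0\le\sigma\le f(x)\le f(D)$. Take the least $\tau$ with $\sigma_\tau\ge\sigma$. Then $\delta_\tau\le\delta$ and $\sigma_\tau\le\sigma+\epsilon\max(1,\sigma)\le\sigma+\epsilon f(x)$. ∎

**Lemma A.1.** *Some solution with $O(n^2)$ edges and simple paths has typed cost $(1+O(\epsilon))\mathrm{OPT}$.*

*Proof.* Take a solution of cost at most $(1+\epsilon)\mathrm{OPT}$ and give each edge its best type. Reroute each pair along a path of least toll. Break ties by a generic positive infinitesimal perturbation of the tolls. Any two paths now intersect in at most one subpath.

The terminals and the ends of these subpaths divide the used network into $O(n^2)$ pieces, and the flow is constant on each piece. Replace each piece by a segment of the best type for that flow. ∎

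## Appendix B: Shortcuts

We first treat a single scale. Write $\mathrm{dist}_T$ for distance along a forest $T$, which is infinite between components.

**Lemma B.1.** *For every $\eta>0$ there are $A_1$ and $\kappa_1$, depending only on $\eta$ and $d$, with the following property. Let $\mu>0$ and $\rho=A_1\mu$. Let $T$ be a finite forest whose components have diameter at least $\rho$. Then there are a set $E$ of segments of length at most $\mu$ joining points of $T$, and a forest $T'\subseteq T\cup E$, such that:*

(a) *any $x,y\in T$ with $|x-y|\le\mu$ are joined in $T\cup E$ by a path of length at most $\kappa_1\mu$;*

(b) *for each component of $T$, a single component of $T'$ is within $\mathrm{dist}_T$-distance $\rho$ of all its points;*

(c) *$\mu\cdot\#E\le\eta(|T|-|T'|)$.*

*Proof.* **The segments.** Call $x,y\in T$ *partners* if $|x-y|\le\mu$ and $\mathrm{dist}_T(x,y)>\rho$. It is enough to prove (a) for partners.

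Among the points that have a partner, choose a maximal set $Z$ with pairwise $\mathrm{dist}_T$-distances at least $\rho$. Assign each point that has a partner to a member of $Z$ within $\mathrm{dist}_T$-distance $\rho$. This forms at most $\#Z$ *clusters*.

Consider the cubes of side $2\rho$ with corners in $\rho\mathbb Z^d$. Any two partners lie in a common cube. For each cube, form a graph on the clusters that meet it. Two clusters are adjacent if they contain points of the cube at distance at most $\mu$.

The cube is covered by $m$ sets of diameter $\mu$, where $m$ depends only on $A_1$ and $d$. The clusters that meet one such set form a clique. So a shortest path in the graph has at most $2m$ vertices.

Take a breadth-first spanning forest of the graph. For each of its edges, put into $E$ a segment that witnesses the adjacency. Any two partners are now joined by a path of length at most $(4m+1)2\rho+4m\mu$, which proves (a).

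For each $z\in Z$, also choose a partner $z'$ and put $zz'$ into $E$. Each cluster meets a number of cubes bounded in terms of $d$. Hence $\#E\le c_d\,\#Z$, where $c_d$ depends only on $d$.

We shall find $T'$ satisfying (b) with $|T|-|T'|\ge\rho\,\#Z/96$. Then (c) holds for $A_1=\max(32,\,96c_d/\eta)$.

**The smaller forest.** In this part, balls are open and measured by $\mathrm{dist}_T$. The balls of radius $\rho/2$ about the points of $Z$ are disjoint. Draw an arc from $z$ to $u\in Z$ if $z'$ lies in the ball of $u$. This digraph has no loops and out-degree at most one, so it is 3-colourable. Let $Z_1$ be a largest colour class, and let $h=\#Z_1\ge\#Z/3$.

Root each component of $T$. Let $T^\circ$ consist of the points that have a descendant at distance at least $\rho/4$. It contains every root, and every point of $T$ is within $\rho/4$ of it. Let $t$ be the number of points of $T^\circ$ with no proper descendant in $T^\circ$. Then $|T|-|T^\circ|\ge t\rho/4$. Also, $T^\circ$ has at most $t$ components and at most $t$ branch points.

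If $t\ge h/4$, take $T'=T^\circ$.

Otherwise, let $Z_2$ consist of the $z\in Z_1$ whose ball of radius $\rho/4$ contains no branch point of $T^\circ$. Then $\#Z_2\ge3h/4$. For each $z\in Z_2$, add to $T^\circ$ the paths that join $z$ and $z'$ to it. Each of these paths has length at most $\rho/4$.

By the choice of $Z_1$, the only added path that can meet the ball of radius $\rho/4$ about $z$ is the one from $z$. So this ball now contains at most one branch point. It contains no end of a segment $uu'$ with $u\in Z_2$, other than $z$.

Now add the segments $zz'$ for $z\in Z_2$, one at a time. At most $t$ of them join different components. Each of the others closes a cycle. That cycle contains an arc of length $\rho/4$ that starts at $z$ and runs through its ball. This arc has an open subarc of length $\rho/8$ with no branch point, and we delete that subarc. The result is again a forest, and no two remaining points have been separated.

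Let $T'$ be the final forest. It satisfies (b), and
$$|T|-|T'|\ge\frac h2\cdot\frac\rho8-h\mu\ge\frac{h\rho}{32}\ge\frac{\rho\,\#Z}{96}.\qquad∎$$

*Proof of Lemma 4.1.* Put $\mu_k=(\sqrt d+6)\lambda_k$, $\rho_k=A_1\mu_k$ and $A_0=A_1(\sqrt d+6)+2$. Then $\sum_{i<k}\rho_i\le\lambda_k$.

Let $T_0=T$. Obtain $T_{k+1}$ from $T_k$ by deleting the components of diameter less than $\rho_k$ and then applying Lemma B.1 with $\mu_k$. The forests are eventually empty. We add to $T$ all the segments produced along the way. The bounds on their number and length follow by summing (c). The deletions serve only for this accounting, and nothing is removed from the network.

Let $K$ be a component of $T$ of diameter at least $A_0\lambda_k$. We claim that, in the enlarged network, all of $K$ is within distance $\sum_{i<k}\rho_i\le\lambda_k$ of one component of $T_k$. Such a component has diameter at least $(A_0-2)\lambda_k=\rho_k$, so it is not deleted at step $k$. The claim therefore follows from (b) by induction on $k$.

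Thus the points $x,y$ of the lemma are within network distance $\lambda_k$ of points $x',y'$ in surviving components of $T_k$. We have $|x'-y'|\le\mu_k$. Now (a) gives the required path, with $\kappa_0=2+\kappa_1(\sqrt d+6)$. ∎

## Appendix C: Core radii

*Proof of Lemma 4.5.* Write $w_e=f(\varphi_e)$, and let $W$ be the total weight of the crossings of $H$. Let $M=P^{O(1)}$ bound the number of members of $X_i$ in any ball of radius $2^{i+1}$. We show that for each integer $q\ge1$,
$$\sum_i\ \sum_{e\in X_i:\ \rho_i(e)>2^{i-q}}w_e=O(q\log P)\,W.\tag{5}$$
The lemma follows, because
$$\min\big(1/r,\ \rho/2^i\big)\le\sum_{q>\log r}2^{1-q}\,\mathbf 1[\rho>2^{i-q}].$$

Restrict $i$ to one residue class modulo $q+1$. It is enough to bound the restricted sum by $O(\log P)\,W$. For $e\in X_i$ put
$$V_i(e)=W_i(e,2^{i+1}),\qquad V_i^-(e)=W_i(e,2^{i-q}).$$
We always have $V_i(e)\ge V_i^-(e)\ge w_e$. If $\rho_i(e)>2^{i-q}$, then $V_i(e)\ge2V_i^-(e)$. So it is enough to bound $\sum_i\sum_{e\in X_i}w_e\ln\big(V_i(e)/V_i^-(e)\big)$.

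The levels of the residue class at which $e\in X_i$ form an initial segment of it. Let $i(e)$ be the last of them, and write $i'=i-q-1$. Rearranging the sum gives
$$\sum_{i\le i(e)}\ln\frac{V_i(e)}{V_i^-(e)}\le\ln\frac{V_{i(e)}(e)}{w_e}+\sum_{q+1\le i\le i(e)}\ln\frac{V_{i'}(e)}{V_i^-(e)}.\tag{6}$$

For the first term on the right we use
$$w_e\ln\frac{V_{i(e)}(e)}{w_e}\le w_e\ln(ML)+\frac{V_{i(e)}(e)}{ML}.$$
At each level $i$, a crossing is counted in $V_i(e)$ for at most $M$ members $e$ of $X_i$. Hence $\sum_eV_{i(e)}(e)\le(L+1)MW$. The first terms of (6), weighted by $w_e$, therefore sum to $O(\log P)\,W$.

For the remaining terms, note that $2^{i'+1}=2^{i-q}$. Thus $V_{i'}(e)-V_i^-(e)$ is the weight of $X_{i'}\setminus X_i$ within distance $2^{i-q}$ of $p_e$. Using $\ln(1+x)\le x$, we get
$$\sum_{e\in X_i}w_e\ln\frac{V_{i'}(e)}{V_i^-(e)}\le\sum_{y\in X_{i'}\setminus X_i}w_y\sum_{e\in X_i:\ |p_e-p_y|\le2^{i-q}}\frac{w_e}{V_i^-(e)}.$$

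Cover the ball about $p_y$ by $O(1)$ sets of diameter $2^{i-q}$. For $e$ in one of these sets, $V_i^-(e)$ is at least the weight of $X_i$ in that set. So each set contributes at most $1$ to the inner sum, which is therefore $O(1)$.

Each $y$ lies in $X_{i'}\setminus X_i$ for at most one $i$ of the residue class. The remaining terms of (6) thus have weighted sum $O(W)$, and (5) follows. ∎
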